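\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\lam}{{\rm lam}}
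\newcommand{\ex}{{\rm ex}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\NS}{NS}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*}

\title[Loss of uniqueness after blow-up]{Loss of uniqueness after blow-up for the Navier-Stokes equations with smooth data and smooth force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a smooth force for which the Navier-Stokes equations in the half space, started from rest, have two different suitable Leray-Hopf solutions. They are smooth away from one space-time point and separate immediately after it. The same holds in the whole space, on the torus, and in smooth bounded domains. Earlier examples of Leray-Hopf non-uniqueness have a singular initial velocity or a singular force. The main difficulty is to continue a flow through its singularity with enough control to pass a perturbation from infinitely small scales to finite ones.
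\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the forced Navier-Stokes equations
\begin{equation}\label{eq:NS}\tag{NS}
\NS(u,p):=\p_tu-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \div u=0
\end{equation}
in the half space $\R^3_+$ with the no-slip condition. Our arguments apply equally to $\R^3$, to $\bT^3$, and to smooth bounded domains, and $\cO$ denotes any of these.

A Leray-Hopf solution exists for all time, and it is unique for as long as it stays smooth. The question we address is the one which Ladyzhenskaya~\cite{Lad} regarded as the central problem of the theory:
\begin{quote}
\emph{Do smooth initial data and a smooth force determine the flow?}
\end{quote}

Jia and \v Sver\'ak~\cite{JS14,JS15} proposed that uniqueness fails for data with a point singularity. Their program began with a local-in-space smoothing theorem, which Albritton, Barker, and Prange~\cite{ABP} extended to the half space and applied to potential singularities. Non-uniqueness is now known in two settings. Albritton, Bru\'e, and Colombo~\cite{ABC,ABC2} proved it with a force which is singular at the initial time. Hou, Wang, and Yang~\cite{HWY} proved it, with computer assistance, for zero force and a singular initial velocity; see also~\cite{CIJP,HQSZ}. In all of these works the singularity is part of the data. The constructions which start from smooth data, such as~\cite{BV,CDP}, leave the Leray-Hopf class.

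It is also known that smooth data can produce a singularity. OpenAI~\cite{OAI} constructed finite-time blow-up with a smooth force, and Lei and Ren~\cite{LR} simplified the proof. An unforced example has been announced by Alp\"oge and Buckmaster, see~\cite[Section 1.3]{LR}. These are results about the flow up to the singular time. Blow-up need not by itself destroy uniqueness, as Galdi and Gazzola~\cite{GG} showed with non-smooth forces. There are three obstacles to joining the two lines of research.

\begin{enumerate}
\item The known smoothly forced singularities are Type~II. At the singular time, the velocity has infinite Reynolds number at small scales, and no perturbation theory describes what follows. Localized smoothing only controls the flow away from the singular point.
\item In a blow-up construction, any error which vanishes to infinite order can be put into the force. For non-uniqueness, two solutions must have \emph{exactly} the same force. Gr\"onwall's inequality loses a factor $\exp(t^{-c})$ after the singularity, so it cannot remove such errors.
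\item The available instabilities are transient: each wave grows and is then killed by viscosity. We have no unstable eigenvalue of the kind used in~\cite{JS15,ABC,HWY}.
\end{enumerate}

Our main result answers the question in the negative.

\begin{theorem}[Non-uniqueness from smooth data]\label{thm:main}
Let $x^*\in\cO$. There exist a force $f$, which vanishes near $t=0$ and belongs to $C^\infty([0,2];H^k(\cO))$ for every $k$, and two suitable Leray-Hopf solutions $u^+,u^-$ of~\eqref{eq:NS} on $\cO\times[0,2]$ with force $f$ and zero initial data, such that:
\begin{enumerate}[label=(\roman*)]
\item $u^\pm$ are smooth on $(\overline\cO\times[0,2])\setminus\{(x^*,1)\}$, belong to $C([0,2];L^2)$, and satisfy the global and local energy equalities;
\item $u^+(t)=u^-(t)$ for $t\le1$, and $u^+(t)\ne u^-(t)$ for all $t>1$ close to $1$;
\item $\norm{u^\pm(t)}_{L^\infty}\sim|t-1|^{-(1+\delta)/2}$ as $t\to1$, for some $\delta>0$.
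\end{enumerate}
When $\cO=\R^3$, the force may be taken in the Schwartz class in $x$.
\end{theorem}

\begin{remark}
One may cut off $f$ near $t=2$ and continue $u^\pm$ as Leray-Hopf solutions for all time. The theorem does not settle the case $f=0$, and the singular point lies in the interior of $\cO$.
\end{remark}

Theorem~\ref{thm:main} follows from two results. The first gives a flow which passes through a singularity. Write
\[
\cL_uw:=\p_tw-\Delta w+u\cdot\nabla w+w\cdot\nabla u ,
\]
and let $\bP$ be the Leray projector. We say that $u$ is \emph{amplifying} if, for all small $\mu>0$, there is a divergence-free $\phi_\mu\in C_0^\infty(\cO\times(2\mu,3\mu))$ with
\begin{equation}\label{eq:amplifying}
\sup_t\norm{\phi_\mu(t)}_{L^2}=1,\qquad \sup_t\norm{\bP\cL_u\phi_\mu(t)}_{L^2}=O(\mu^\infty).
\end{equation}

\begin{theorem}[Flow through a singularity]\label{thm:through}
There is $\delta\in(0,1/100)$ with the following property. For every neighborhood of the origin in $\R^{3+1}$, there is a pair $(u,p)$ supported in it and smooth away from the origin, such that $\div u=0$ and $\NS(u,p)$ extends to a function in $C_0^\infty(\R^{3+1})$. With $\lambda\sim|(x_1,x_2)|+|x_3|^{1/(1-\delta)}+|t|^{1/2}$,
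\begin{equation}\label{eq:ubounds}
|u|+|p|^{1/2}\les\lambda^{-1-\delta},\qquad|\nabla u|\les\lambda^{-2-2\delta},\qquad|\p^\alpha_{x,t}u|\les_\alpha\lambda^{-C_\alpha}.
\end{equation}
Moreover, $\norm{u(t)}_{L^\infty}\sim|t|^{-(1+\delta)/2}$ as $t\to0$, and $u$ is amplifying in every domain containing its support.
\end{theorem}

The second converts transient amplification into an exact solution of a linearized equation. It uses nothing else about the structure of $u$.

\begin{theorem}[Branching criterion]\label{thm:branch}
Let $K\subset\cO$ be a closed ball. Let $u$ be smooth and divergence free on $\cO\times(0,\infty)$ and supported in $K\times(0,1]$. Suppose that $|\p^\alpha_{x,t}u|\les_\alpha t^{-C_\alpha}$, that $|u|+|\nabla u|\le t^{-2}$ for small $t$, and that $u$ is amplifying. Then there are a divergence-free $b\in C_0^\infty(\cO\times\R)$ and a field $w\not\equiv0$, belonging to $C^\infty(\R;L^2_\sigma\cap H^1_0\cap H^k)$ for every $k$, such that
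\[
\bP\cL_{u+b}\,w=0\quad\text{for }t>0,\qquad b=w=0\quad\text{for }t\le0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Translate $(x^*,1)$ to the origin. Take $u$ from Theorem~\ref{thm:through}, with small support, and $b,w$ from Theorem~\ref{thm:branch}. Write $\cL_{u+b}w=-\nabla\pi$ and set $u^\pm=u+b\pm w$, $p^\pm=p\pm\pi$. Then
\[
\NS(u^\pm,p^\pm)=\NS(u,p)+\cL_ub+b\cdot\nabla b+w\cdot\nabla w=:f
\]
does not depend on the sign.\footnote{Placing two solutions symmetrically about a background is a device of Golovkin~\cite{Gol}; see also~\cite{DM}.} The force is smooth, since $b$ vanishes to infinite order at $t=0$ and the derivatives of $u$ grow polynomially. By uniqueness for the linear equation at positive times, $w(t)\ne0$ for all small $t>0$.

The set $\{\lambda\le\ell\}$ has measure $\sim\ell^{5-\delta}$, and its time slices have measure $\les\ell^{3-\delta}$. Hence~\eqref{eq:ubounds} gives $u^\pm\in C_tL^2_x\cap L^2_tH^1_x$. Removing this set by a smooth cut-off produces errors $O(\ell^{1-4\delta})$ in the weak formulation and in the energy equalities, so these hold across the origin.

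If $\cO=\R^3$, then $\curl w$ solves the heat equation with a smooth, compactly supported source. We replace $w\cdot\nabla w$ by the Schwartz function $\curl w\times w$ and adjust the pressure.
\end{proof}

\subsection*{Strategy of the proof}
The flow in Theorem~\ref{thm:through} is a slender axisymmetric vortex together with short waves, whose Reynolds stress cancels the error of the vortex. This framework is due to OpenAI~\cite{OAI}. From that work we take the anisotropic scaling, the five moments, the cone of admissible stresses and its relaxation by loops, the exponential data on the axis, and the pulses placed on an auxiliary torus. An exactly unforced core is used in~\cite{LR}, and the underlying instability is that of Leibovich and Stewartson~\cite{LS}. Since we need these tools on both sides of the singular time, we prove all of them.

The new point in Theorem~\ref{thm:through} is a vortex profile which exists for $t<0$ and $t>0$ at once. Where the vortex is stable, the relaxed cone condition only asks that energy be dissipated at each radius. We show that fast radial waves redistribute the dissipation in the radius at will, and that thin jets redistribute it along the axis. The condition then reduces to two integral inequalities, one for each sign of $t$.

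For Theorem~\ref{thm:branch}, we treat $b$ as a control. Near time $\mu$, some direction is amplified by more than any power of $1/\mu$. Three short interactions with $b$ move a polynomially small part of the current perturbation into that direction. The non-locality of the pressure, which is the main difficulty in~\cite{ABP}, is what makes this possible. The gain beats the loss even if $b=O(\mu^N)$ with $N$ arbitrary, and we iterate over scales. The interactions resemble those in~\cite{AS}, and the passage from scale to scale resembles~\cite{CP}.

\subsection*{Notation}
We use cylindrical coordinates $(r,\theta,z)$ and write $y=r^2/2$. Pairs $S=(S_\theta,S_z)$ are identified with tangential vectors, and $S^\perp=(-S_z,S_\theta)$. On scalar functions, the subscripts $r,y,z,t,\xi$ denote derivatives. We write $O(\mu^\infty)$ for a quantity which is $O(\mu^N)$ for every $N$. Auxiliary letters are reused in different proofs.

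In Sections~\ref{sec:prelim}--\ref{sec:pulses} and the appendix, the viscosity in $\NS$ and $\cL_u$ is a small constant $\nu$. The change $u\mapsto\nu^{-1}u(x,t/\nu)$ restores viscosity one.

\section{Preliminaries}\label{sec:prelim}

Let $\delta\in(0,1/100)$ and $Z\ge1$. Consider the dilations $(y,z,t)\mapsto(\ell^2y,\ell^{1-\delta}z,\ell^2t)$. A function has \emph{degree} $m$ if it is multiplied by $\ell^m$ when $\ell=2$. It is \emph{fully homogeneous} if this holds for all $\ell>0$. For $(z,t)\neq0$, define an analytic function $q>0$ of degree $2$ by
\[
\vt^2+\zeta^2=1,\qquad\vt:=t/q,\qquad\zeta:=Zz\,q^{-(1-\delta)/2},
\]
and put $X=y/q$. With $H=2\vt^2+(1-\delta)\zeta^2$, we have
\begin{equation}\label{eq:qder}
q_t=\frac{2\vt}H,\qquad zq_z=\frac{2q\zeta^2}H,\qquad q\vt_t=\frac{(1-\delta)\zeta^2}H,\qquad z\vt_z=-\frac{2\vt\zeta^2}H .
\end{equation}
Estimates for functions with a degree are understood on $1\le q\le4$. The \emph{exterior flow} is the pure swirl with angular velocity
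\[
\Omega_e=(2y)^{-1}\p_yJ_e,\qquad J_e=y^{-\delta/2}(y-t).
\]

A \emph{profile} is a pair $(\Omega,W)$ of smooth functions on $\{y>0\}$, of degrees $-2-\delta$ and $-1-\delta$, which equals $(\Omega_e,0)$ for large $X$. We allow power singularities at $y=0$ for which the integrals below converge. Set
\[
\Gamma=2y\Omega,\qquad p=-\int_y^\infty\Omega^2\,dy',\qquad(J,\psi,F,N)=\int_0^y(\Gamma,\,W,\,W\Gamma,\,W^2+p)\,dy' .
\]
The associated velocity $-r^{-1}\psi_ze_r+r\Omega e_\theta+We_z$ is divergence free. With $D=\p_t+W\p_z-\psi_z\p_y$, we have $D\Gamma=-A_y$ and $DW+p_z=-B_y$, where
\begin{equation}\label{eq:AB}
A=-J_t-F_z+\psi_z\Gamma,\qquad B=-\psi_t-N_z+\psi_zW .
\end{equation}
The \emph{inertial stress}, the \emph{shear}, and the \emph{stress} are
\[
I=(A/r^2,\,B/r),\qquad S=(r^2\Omega_y,\,rW_y),\qquad T=I+\nu S .
\]
If axial viscosity is omitted, the tangential components of the Navier-Stokes residual are $-(\p_r+2/r)T_\theta$ and $-(\p_r+1/r)T_z$.

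Let $\cE=-I\cdot S=-A\Omega_y-BW_y$ and $e=y\Omega^2+W^2/2$. Multiplying the two equations by $\Omega$ and $W$ gives, for fixed $y_1$,
\begin{equation}\label{eq:energy}
\int_0^{y_1}\cE\,dy=-\p_t\int_0^{y_1}e\,dy-\p_z\int_0^{y_1}W(e+p)\,dy+\big[\psi_z(e+p)-\Omega A-WB\big]_{y=y_1}.
\end{equation}

\begin{definition}\label{def:adm}
Suppose that $\Omega>0$ and $S_\theta<0$. Put $a=|S_\theta|/\Omega$ and $\kappa=|S|^2/(\Omega|S_\theta|)$. The triple $(\Omega,I,S)$ is \emph{stable} if $\kappa<2$. It is \emph{admissible} if
\begin{equation}\label{eq:cone}
\kappa>2,\qquad T\cdot S<0,\qquad(\kappa-2)(T\cdot S^\perp)^2<2(T\cdot S)^2 .
\end{equation}
It is \emph{weakly admissible} if it is admissible, or if $\kappa\le2$ and $\cE>2\nu\Omega|S_\theta|$.
\end{definition}

When $\kappa=2$, the last inequality says $T\cdot S<0$. Hence weak admissibility is an open condition on $(\Omega,I,S,\nu)$, $\nu\ge0$. Stability says that $S/\Omega$ lies in the open disc of center $(-1,0)$ and radius $1$. For $\nu=0$, weak admissibility is equivalent to
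\begin{equation}\label{eq:cone0}
I\cdot S<0,\qquad(I\cdot S^\perp)^2<2\Omega|S_\theta||I|^2 .
\end{equation}
If in addition $W_y=0$, this reads
\begin{equation}\label{eq:cone00}
A>0,\qquad(a-2)r^2B^2<2A^2 .
\end{equation}

The five \emph{moments} of a profile are the following functions of $(z,t)$: the values of $\psi$, $J-J_e$, and $F$ for large $y$, the integral $N|_{y=\infty}=\int_0^\infty(W^2-y\Omega^2)\,dy$, and the axis pressure $P=p|_{y=0}$. A profile is \emph{balanced} if the first four vanish. In that case $A=y^{-\delta/2}$ and $B=0$ for large $X$, and $\kappa=a\to2+\delta$ as $X\to\infty$. So a balanced profile is admissible for large $X$, uniformly for $0\le\nu\le1/4$.

\begin{lemma}[Repair of moments]\label{lem:repair}
Suppose that a profile equals the exterior flow for $X\ge X_1$. Let five smooth functions of $(z,t)$, with the degrees of the moments, have sufficiently small $C^1$ norm $\eta$. Then there is a perturbation of the profile, supported in $\{X_1<X<2X_1\}$ and $O(\eta)$ in $C^1$, which changes the moments by these functions. It is fully homogeneous if they are.
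\end{lemma}

\begin{proof}
To first order, and up to constant factors, a perturbation $(\Omega',W')$ changes the moments by the integrals of $\Omega'$ against $y,y\Omega_e,\Omega_e$ and of $W'$ against $1,y\Omega_e$. The functions in each list are analytic and behave like different powers of $y$ at infinity. So they are linearly independent on every interval. Take $\Omega'$ and $W'$ to be combinations of them times a bump function of $X$, and apply the inverse function theorem to the five coefficients.
\end{proof}

We often use the following consequence of~\eqref{eq:AB}. Where $X\sim1$, the stress $I$ depends continuously on $\Omega$, $W$, and the $(z,t)$-derivatives \emph{at fixed $X$} of $J,\psi,F,N$. It involves no radial derivative of the profile.

\section{Construction of the profile}\label{sec:profile}

\begin{proposition}[Two-sided profile]\label{pro:profile}
There exist $\delta,Z,\nu,d_0>0$, a balanced profile which is smooth up to $y=0$ for $(z,t)\ne0$, and a smooth function $X_e(z,t)>0$ of degree zero, with the following properties. Put $d=X/X_e-1$. There is a smooth non-decreasing weight $\omega(d)$, zero for $d\le0$, a positive multiple of $e^{-d_0/d}$ for small $d>0$, and constant for $d\ge d_0$, such that:
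\begin{enumerate}[label=(\roman*)]
\item For $d\le d_0$, the difference between $(\Omega,W,p)$ and the laminar flow $(\Omega,W,p)^\lam$ of Lemma~\ref{lem:core} vanishes when $d\le 0$, and each of its derivatives is $O(d^{-C}\omega)$.
\item The profile is admissible for $d>0$. The quotient $T/\omega$ extends continuously to $d=0$, and there~\eqref{eq:cone} holds with $T/\omega$ in place of $T$.
\end{enumerate}
\end{proposition}

\subsection*{Summary of the method}
We first set $\nu=0$ and write down a profile which is weakly admissible for $X\ge1/4$, stable for $X\le1/2$, and whose stable part dissipates energy on average over each time slice. Thin jets then make it dissipate on average over each cross-section. Next we insert a viscous core. Radial waves make the dissipation positive at each point, and a fine oscillation of the shear turns weak admissibility into admissibility.

Below, $g(z,t):=\int_0^{q/3}\cE\,dy$ and $W_0:=(1-\vt)z/q$.

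\begin{lemma}[Outer profile]\label{lem:outer}
For suitable $Z$ and $\delta$, there is a balanced, fully homogeneous profile such that:
\begin{enumerate}[label=(\alph*)]
\item it is stable for $X\le1/2$, and weakly admissible with $\nu=0$ for $X\ge1/4$;
\item for $X\le1/8$, $W=0$ and $\Omega=\Omega_c(z,t)X^{-b}$, where $b=9/10+\delta/2$;
\item $\int_\R g(z,\pm1)\,dz>0$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Axial redistribution]\label{lem:axial}
There is a balanced, fully homogeneous profile which satisfies (a) and $g>0$, and which equals $(\Omega_a(z,t)X^{-1/4},W_0)$ for $X\le\rho_1$, for some $\rho_1>0$. Its axis pressure $P$ is analytic, and
\begin{equation}\label{eq:alpha}
\alpha:=\p_tW_0+W_0\p_zW_0+P_z\ne0\qquad\text{at }(z,t)=(0,\pm1).
\end{equation}
\end{lemma}

\begin{lemma}[Laminar core]\label{lem:core}
Let $P$ be as in Lemma~\ref{lem:axial}. There is a smooth function $\xi_e(\vt,\zeta)>0$ with the following property. Let $\Lambda$ be large, $\nu\le\nu(\Lambda)$, and $\xi=\Lambda X/\nu$. For $\xi\le2\xi_e$ and small $q$, the unforced Navier-Stokes equations have an exact axisymmetric solution
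\[
\Omega^\ex=\nu^{-\frac14}e^{-\Lambda\vt}q^{-1-\frac\delta2}f_1,\qquad W^\ex=W_0+\Lambda^{-1}q^{-\frac{1+\delta}2}f_2,\qquad p^\ex=P+q^{-1-\delta}f_3,
\]
where the $f_i$ are smooth functions of $(\xi,\vt,\zeta,q^\delta)$, equal to $1,0,0$ at $\xi=0$.

Let $(\Omega,W,p)^\lam$ be obtained by setting the last argument to zero. This flow satisfies $p_y=\Omega^2$ and $T=0$, and its functions $f_1,f_2$ are bounded in $C^1$ independently of $\Lambda$ and $\nu$. On $\xi=\xi_e$, it has $f_1\ges1$, $S_\theta<0$, and $\kappa>2$.
\end{lemma}

Lemma~\ref{lem:core} is proved in Appendix~\ref{app:core}.

\begin{lemma}[Radial redistribution]\label{lem:radial}
Let a balanced profile satisfy $\Omega_y<0$ in $U=\{X_1(z,t)<X<X_2\}$, where $X_1>0$ has degree zero. Let $\Phi$ be smooth, of degree $-2-2\delta$, and supported in $U$. Then there is a sequence of profiles with the same moments, equal to the given one for $X\le X_1$, along which $\Omega,W,S$ change by $o(1)$, $I$ changes by $o(1)$ outside $U$, and $\cE$ changes by $\Phi_y+o(1)$.
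\end{lemma}

\begin{lemma}[Loops]\label{lem:loops}
Let a balanced profile be weakly admissible for $d>0$, with $S_\theta<0$ and $\kappa>2$ on $d=0$. Then it can be modified in $\{d\ge d_1\}$, for some $d_1>0$, so that it keeps its moments and is admissible for $d>0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
\emph{1. Ansatz.} Fix a smooth concave $\Gamma_*$ on $(0,\infty)$ which is a multiple of $X^{1/10}$ for $X\le1/2$ and equals $1$ for $X\ge1$. Let $c_0=\int_0^1(1-\Gamma_*)$. Fix a bump function $\psi_*\ge0$ supported in $(1/8,1/4)$. Let $\sigma=\delta s(X)$, where $s$ is smooth and non-decreasing, $s=0$ for $X\le1$, and $s=\log X$ for $X\ge2$.

Fix smooth $\chi_0,\chi_1,\chi_2\colon\R\to[0,1]$ as follows. The function $\chi_0$ equals $1$ on $(-\infty,29]$ and vanishes near $30$. The function $\chi_1$ is supported in $(2,29)$, equals $1$ on $[15,16]$, and has $|\chi_1'|\le1/12$. The function $\chi_2\not\equiv0$ is supported in $(1,2)$.

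They will be evaluated at $\varphi=\varphi(\sigma)$. Here $\varphi$ is smooth, $\varphi(0)=30$, $\varphi'<0$ on some interval $[0,\sigma_e)$, and $\varphi=0$ beyond it. We require $\varphi=e^{-1/(\sigma_e-\sigma)}$ just below $\sigma_e$, and $|\varphi'|\le1/4$ where $1\le\varphi\le2$. For $|\Theta|\le1$, define $k(\Theta)>0$ by
\begin{equation}\label{eq:k}
\int_0^\infty e^{-\sigma-2\Theta\varphi}\big(k^2\chi_1^2-\tfrac12\big)\,d\sigma=0 .
\end{equation}
If $15\le\varphi\le16$ on $[1/n,n]$, then $k\to2^{-1/2}$ in $C^1$ as $n\to\infty$. We fix $\varphi$ so that $k\le9/10$ and $|k'|\le1/4$.

Let $\Theta=h(\vt)$, where $h(\vt)=\frac13(\vt+\arctan(\vt/\eta))$. This function is odd, and $|h|\le1$, $h'\ge1/3$, $|\vt h'|\le1$. With $\gamma=y^{-\delta/2}e^{-\Theta\varphi}$, we define the profile through its primitives:
\begin{equation}\label{eq:ansatz}
\begin{aligned}
J&=\gamma\,q\,G-t\,y^{-\delta/2}\chi_0,&G&=\int_0^X\Gamma_*+c_0\chi_0,\\
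\psi&=\eps_0Zz\,e^{30\Theta}\psi_*(X)+r\gamma c,\qquad&c&=k_1\chi_1+k_2\chi_2 .
\end{aligned}
\end{equation}
The coefficients $k_1,k_2$ are functions of $(\vt,\zeta)$. We choose $\eps_0$ small, $Z$ large, $\eta$ small, and $\delta$ small, in this order. We work on $q=1$, and implicit constants never depend on $\delta$.

Property (b) is immediate. For $X\le1/2$ we have $a=2b<1.81$ and $S_z/\Omega=O(\eps_0)$ with an absolute constant, so the profile is stable there. For $X\ge1/4$ and $\sigma\le\sigma_e$, we have $\gamma\sim1$ and
\begin{equation}\label{eq:Gamma}
\Gamma=\gamma\Gamma_*+O(\delta),\qquad y\Gamma_y=\gamma X\Gamma_*'+O(\delta),\qquad1\les a\le2+O(\delta).
\end{equation}

\emph{2. Moments.} For large $X$, $\psi=0$ and $J=J_e$. The third moment is $-\int\psi\Gamma_y\,dy$, which is affine in $(k_1,k_2)$. On the support of $\chi_2$,
\[
y\Gamma_y=-\delta\gamma\big(\tfrac12+\Theta\varphi'+O(\delta)\big)\sim-\delta .
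\]
The radii there exceed those in the other terms of $\psi$ by a factor $e^{C^{-1}/\delta}$. So this moment vanishes when $k_2$ is a certain affine function of $k_1$, whose coefficients are $O(\delta^\infty)$ in $C^1$. The fourth moment, multiplied by $2\delta$, is then a quadratic polynomial in $k_1$. Its coefficients differ from those in~\eqref{eq:k} by $O(\delta)$ in $C^1$. Hence the profile is balanced for smooth functions
\begin{equation}\label{eq:k12}
k_1=k(\Theta)+O(\delta),\qquad k_2=O(\delta^\infty)\qquad\text{in }C^1 .
\end{equation}

\emph{3. Weak admissibility.} By~\eqref{eq:qder}, $q_t\Theta\ge0$ and
\[
\cG:=-\p_t\log\gamma=\Theta_t\,\varphi+\delta\,q_t\Theta\,|\varphi'|\,Xs'\ge0 .
\]
For $X\ge2$ we have $\cG\ges(\zeta^2+\delta)\varphi$, since $|\varphi'|\ges\varphi$. We distinguish three zones.

\emph{3a. $X\ge1/4$ and $\varphi\ge29$.} Here $\psi=0$, and $F=-C_\delta\eps_0Zz\,q^{-\delta/2}$ with $C_\delta\sim1$. Since $G-XG_X$ is bounded, $-J_t=\gamma G\,\cG+O(1)$, with a constant independent of $Z$ and $\eta$. We fix $Z$ so large that $-F_z$ dominates this error. Then
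\[
A\ges1+X(\zeta^2+\delta).
\]
Next, $B=-N_z$ and $N=\int_0^y(W^2-y'\Omega^2)\,dy'+yp$. The $z$-derivatives of $q$, $\Theta$, and $z^2$ are $O(|\zeta|)$, so $|B|\les|\zeta|\log(2+X)$. By~\eqref{eq:Gamma},
\[
(a-2)r^2B^2\les\delta\log^2(2+X)\,X\zeta^2\le o(1)\,(1+\delta X)\,X\zeta^2\qquad\text{as }\delta\to0 .
\]
This proves~\eqref{eq:cone00}.

\emph{3b. $1\le\varphi\le29$.} Here $1/r=O(\delta^\infty)$. Since $F_z,\psi_z=O(r)$ and $N_z=O(1/\delta)$, we find
\[
I=\tfrac12\gamma\cG\big((1,m)+O(\delta^\infty)\big),\qquad m=2c-2c_t/\cG,\qquad S/\Omega=(-2,-c)+O(\delta).
\]
The $t$-derivative of a function of $(\vt,\zeta)$ carries a factor $\zeta$. So~\eqref{eq:k12} gives
\[
|c_t|\le\tfrac14\Theta_t+\tfrac1{12}\delta|q_t||\varphi'|+O(\delta|\zeta|+\delta^2).
\]
The first term is at most $\cG/4$, and the last is $o(\cG)$. The second is at most $\cG/2$ if $|\vt|\ge1/2$, because then $|\Theta|\ge1/6$. Otherwise $\zeta^2\ge3/4$ and it is $o(\cG)$. Thus $|m-2c|\le2$. Up to errors $O(\delta)$, the conditions~\eqref{eq:cone0} read $2+cm>0$ and $c^2-4cm<4$. They hold with a margin, since $cm\ge2c^2-2|c|\ge-1/2$ and $|c|\le1$.

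\emph{3c. $0<\varphi\le1$.} Here $\psi=F=0$, so
\[
A=y\gamma\cG+y^{-\delta/2}\ges1+X\delta\varphi\ge(X\delta\varphi)^{3/4}.
\]
Also $B=\p_z\int_y^\infty p\,dy'$. Since $|\varphi'|+|\varphi''|\les\varphi^{3/4}$, we get $|B|\les\delta^{-1}\varphi^{3/4}$. As $1/X=O(\delta^\infty)$, \eqref{eq:cone00} follows. Beyond this zone the profile is the exterior flow.

\emph{4. Dissipation.} For $X\le1/3$, $\Theta_t$ enters $\cE$ only through $J_t\Omega_y+\psi_tW_y$. Since $\Theta_z$ is bounded uniformly in $\eta$ by~\eqref{eq:qder},
\[
g=30\,\Theta_t\int_0^{1/3}\big(J|\Omega_y|-W^2\big)\,dy+O(1),
\]
uniformly in $\eta$. The integral is $\ges1$ for small $\eps_0$. By homogeneity,
\[
g\ge\big(C^{-1}\zeta^2h'(\vt)-C\big)q^{-1-\delta}.
\]
On the lines $t=\pm1$, the integral of $q^{-1-\delta}$ is bounded. The part where $\eta/2\le|\vt|\le\eta$ has length $\sim\eta^{-(1-\delta)/2}$, and there $h'\sim q\sim1/\eta$. It contributes $\ges\eta^{-(1-3\delta)/2}$. This gives (c) for small $\eta$.
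\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:axial}]
The function $g$ has degree $-2-2\delta$. By (c), there is a smooth, positive, fully homogeneous $\widetilde g$ with the same degree and the same integrals over $t=\pm1$. For $t\ne0$, let
\[
Q(z,t)=\int_{-\infty}^z(g-\widetilde g)\,dz'=-\int_z^\infty(g-\widetilde g)\,dz' .
\]
The two formulas show that $Q$ is smooth for all $(z,t)\ne0$.

Let $\rho\to0$. For $X\le1/8$, replace $\Omega$ by $\Omega_c\rho^{-b}\varpi(X/\rho)$. Here $\varpi(s)=s^{-b}$ for $s\ge1$, $\varpi$ is a multiple of $s^{-1/4}$ for $s\le1/2$, and $1/4\le-s\varpi'/\varpi\le b$. Add to $\psi$ the function
\[
yW_0\,\chi(X/\rho)+\rho^{2b-1}\beta(z,t)\,\psi_*\big(X/(8\rho)\big),
\]
where $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$.

For $X\sim\rho$, we have $W=O(\rho^{2b-2})$ and $r\Omega\sim\rho^{1/2-b}$. Since $5/6<b<1$, the profile stays stable. For the same reason, the changes of $J$, $F$, $N$, $\int e$, and $\int W^3$ beyond $X=2\rho$ tend to zero in $C^1$. On $\rho\le X\le2\rho$, we have $\p_y(y\Omega^2+p)=2(1-b)\Omega^2$. An integration by parts shows that $\int W(e+p)$ changes by $-Cq\beta\Omega_c^2+o(1)$ in $C^1$, where $C>0$ is a constant. We choose $\beta$ so that the main term equals $Q$. By~\eqref{eq:energy}, $g$ becomes $g-Q_z+o(1)=\widetilde g+o(1)$.

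Restore the first four moments by Lemma~\ref{lem:repair}, and fix $\rho$ small. A second, arbitrarily small repair makes $q^{1+\delta}P$ a polynomial in $(\vt,\zeta)$ for which~\eqref{eq:alpha} holds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:radial}]
Using a partition of unity and the identity $4\Phi\chi=(\Phi+\chi)^2-(\Phi-\chi)^2$, we write $\Phi$ as a finite sum of terms $\pm\chi^2/2$ and treat them one after another. Each $\chi$ is supported in $U$, and in the disjoint dilates of a set $\{q_1\le q\le2q_1\}$. We define the perturbation on this set and extend it by dilation.

Choose smooth $a_1,a_2$, supported with $\chi$, such that
\[
a_1\Omega_y+a_2W_y=0,\qquad a_1^2/(2y)+a_2^2=\chi^2=:m .
\]
With $\phi=k^7t\pm ky$ and $k\to\infty$, add $\psi_1$ to $\psi$ and $J_1+J_2$ to $J$, where
\[
(J_1,\psi_1)=k^{-4}(a_1,a_2)\cos\phi,\qquad J_2=\frac{km\cos2\phi\pm m_y\sin2\phi}{4k^7\Omega_y}.
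\]
Then $\Omega,W,S$ change by $O(k^{-2})$. So does $\cE-J_t\Omega_y-\psi_tW_y$, which contains no time derivative. In $J_t\Omega_y+\psi_tW_y$, the terms linear in $(J_1,\psi_1)$ are $O(k^{-2})$, by the choice of $a_1,a_2$. The quadratic terms are
\[
\p_tJ_1\,\p_y\Big(\frac{\p_yJ_1}{2y}\Big)+\p_t\psi_1\,\p_y^2\psi_1=\frac k2\,m\sin2\phi\pm m_y\sin^2\phi+O(k^{-1}).
\]
Adding $\Omega_y\p_tJ_2$ leaves $\pm m_y/2+O(k^{-1})$. The other terms involving $J_2$ are $O(k^{-1})$.

The moments are integrals of quadratic expressions. In their increments, the terms free of $\phi$ are $O(k^{-6})$ in $C^1$. The others are $O(k^{-\infty})$ in $C^1$, by integration by parts in $y$. We conclude with Lemma~\ref{lem:repair}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loops}]
Write $S=a\Omega(-1,\tau_0)$, so that $\kappa=a(1+\tau_0^2)$. For small $\eta_0$, the set $\{d\ge0,\ \kappa\le2+\eta_0\}$ is compact modulo dilations and avoids $d=0$. On it, weak admissibility gives $I_\theta-\tau_0I_z>2\nu\Omega+2c$ for some constant $c>0$. (We normalize all quantities to degree zero by powers of $q$.) For $\phi\in\R/2\pi\mathbb Z$ and $\mu\in\R$, set
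\[
\tau(\phi)=\tau_0-\frac c{I_z}\Big(\frac{e^{\mu I_z\sin\phi}}{M(\mu I_z)}-1\Big),\qquad M(x)=\frac1{2\pi}\int_0^{2\pi}e^{x\sin\phi}\,d\phi .
\]
This is smooth across $I_z=0$, has mean $\tau_0$, and satisfies $I_\theta-\tau I_z>2\nu\Omega+c$.

Its variance is $c^2I_z^{-2}\Psi(\mu I_z)^2$, where $\Psi$ is the odd function with $\Psi(x)^2=M(2x)/M(x)^2-1$ and $\Psi>0$ for $x>0$. Since $\log M$ is strictly convex and $M(x)\sim x^{-1/2}e^x$ as $x\to\infty$, $\Psi$ is a diffeomorphism of $\R$. So every smooth function $\varsigma$ arises from a smooth choice of $\mu$, with variance $\varsigma^2$. Take
\[
\varsigma=\chi(\kappa)\sqrt{(2+\eta-\kappa)/a},\qquad\kappa'=\kappa+a\varsigma^2,
\]
where $\eta\le\eta_0$, $0\le\chi\le1$, $\chi=1$ for $\kappa\le2$, and $\chi=0$ for $\kappa\ge2+\eta/2$.

The vectors $\kappa'\Omega(-1,\tau)/(1+\tau^2)$ have mean $S$ with respect to the probability measure $a(1+\tau^2)\,d\phi/(2\pi\kappa')$. They equal $S$ where $\varsigma=0$. Elsewhere, their value of $\kappa$ is $\kappa'\in(2,2+\eta]$. As $\tau$ is bounded independently of $\eta$, they are all admissible with the given $\Omega,I$ when $\eta$ is small. Reparametrizing, we obtain a smooth family of admissible $1$-periodic loops $\mathbf S(h)$ with mean $S$.

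Let $\mathbf U(h)$ be the mean-zero primitive of $\mathbf S-S$. Add $q\,\mathbf U_\theta(nX)/(nr^2)$ to $\Omega$ and $q\,\mathbf U_z(nX)/(nr)$ to $W$. The new shear is $\mathbf S(nX)+O(1/n)$. The profile and its $(z,t)$-derivatives at fixed $X$ change by $O(1/n)$, and hence so do $I$ and the moments. Take $n$ large and apply Lemma~\ref{lem:repair}. Since $P$ is restored, $I$ is unchanged near $d=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:profile}]
Start from Lemmas~\ref{lem:axial} and~\ref{lem:core}, and let $X_e=\nu\xi_e/\Lambda$. We choose $\Lambda$ large, then $\nu$ small, and then $d_0$ small.

\emph{1. Attaching the core.} Fix $\eps_1\in(0,1)$ with $\eps_1\kappa^\lam<1$ on $d=0$. Let $\omega=(1-\eps_1)\omega_0(d/d_0)$, where $\omega_0$ increases smoothly from $0$ to $1$ on $[0,1]$ and $\omega_0(s)=e^{-1/s}$ for small $s>0$. We define a new profile outward from the axis.
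\begin{itemize}[leftmargin=*]
\item For $d\le0$, it is the laminar flow.
\item For $0\le d\le d_0$, it is determined by $S=(1-\omega)S^\lam$.
\item For $d_0\le d\le2d_0$, $S$ passes from $\eps_1S^\lam$ to $(-\Omega/2,0)$ through convex combinations.
\end{itemize}
From there on, the profile is $(\Omega_1X^{-1/4},W_1)$ with functions $\Omega_1,W_1$ of $(z,t)$. By Lemma~\ref{lem:core}, $\log\Omega_1$ is bounded in $C^1$ independently of $\nu$, and $W_1-W_0=O(1/\Lambda)$ in $C^1$. We change $\log\Omega_1$ to $\log\Omega_a$ on $\nu^{1/2}\le X\le\nu^{1/4}$, using a cut-off in $\log X/\log\nu$. We change $W_1$ to $W_0$ on $\rho_1/2\le X\le\rho_1$. We have now joined the profile of Lemma~\ref{lem:axial}, and the result is stable on the closure of
\[
U=\{d>d_0,\ X<1/3\}.
\]

Since $X^{-1/2}$ is integrable, these changes affect the moments and the terms on the right of~\eqref{eq:energy} by $O(1/\Lambda)+o_{\nu\to0}(1)$. For the moments, this holds in $C^1$. We restore all five moments by Lemma~\ref{lem:repair}. Then $g$ is still bounded below, and the profile is weakly admissible for $X\ge1/4$ with the viscosity $\nu$.

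\emph{2. The edge.} The axis pressure is again $P$. So for $0\le d\le d_0$, \eqref{eq:AB} gives $I=-\nu S^\lam+O(d\,\omega)$, uniformly in $d_0$. Hence
\[
T=-\nu\omega\,\big(S^\lam+O(d)\big).
\]
This proves~\eqref{eq:cone} where $\kappa>2$, and the assertion in (ii) about $d=0$. Where $\kappa\le2$,
\[
\cE-2\nu\Omega|S_\theta|=\nu(1-\omega)\,\Omega\,|S^\lam_\theta|\,\big(\kappa^\lam-2+O(d)\big)>0 .
\]
So the profile is weakly admissible for $0<d\le d_0$. Property (i) holds by construction.

\emph{3. Conclusion.} In the core $\cE=\nu|S|^2$, so the integral of $\cE$ over $\{d\le d_0\}$ is $O_\Lambda(\nu)$. Also $\int_U\nu\Omega|S_\theta|\,dy=O_\Lambda(\nu)$. Thus $\cE-2\nu\Omega|S_\theta|$ has positive integral over each section of $U$, and it is positive near both ends. We can therefore choose $\Phi$ supported in $U$ such that $\cE-2\nu\Omega|S_\theta|+\Phi_y>0$ on $\overline U$. Lemma~\ref{lem:radial} gives a profile which is weakly admissible for all $d>0$, and Lemma~\ref{lem:loops} completes the proof.
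\end{proof}

\section{Proof of the passage through the singularity}\label{sec:pulses}

We prove Theorem~\ref{thm:through} by cancelling the stress $T$ with waves and correcting the errors to all orders. We use the profile and the weight $\omega$ of Proposition~\ref{pro:profile}.

For a symmetric axisymmetric tensor $E$,
\begin{equation}\label{eq:div}
\begin{gathered}
(\div E)_r=(\p_r+\tfrac1r)E_{rr}-\tfrac1rE_{\theta\theta}+\p_zE_{rz},\\
(\div E)_\theta=(\p_r+\tfrac2r)E_{r\theta}+\p_zE_{\theta z},\qquad(\div E)_z=(\p_r+\tfrac1r)E_{rz}+\p_zE_{zz}.
\end{gathered}
\end{equation}
We call $E_{r\theta},E_{rz}$ the \emph{active} components and the others \emph{passive}. For a tangential field $K$, let $[K]=e_r\otimes K+K\otimes e_r$ and
\[
\mathcal CK=\div\big([K]+2r\,\p_zK_z\,e_\theta\otimes e_\theta\big)=\big(-\p_zK_z,\ (\p_r+\tfrac2r)K_\theta,\ (\p_r+\tfrac1r)K_z\big).
\]
The field $\mathcal CK$ is divergence free.

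\begin{proof}[Proof of Theorem~\ref{thm:through}]
\emph{Step 0. Local units.} Let $\lambda(y,z,t)>0$ be smooth away from the origin and fully homogeneous of degree one. On $\{d\ge0\}$ we have $r\sim\lambda$. \emph{Band} $j$ is the set $\{\lambda_j/2<\lambda<2\lambda_j\}$, where $\lambda_j=2^{-j}$ and $j$ is large. There we put
\[
\eps=\lambda_j^\delta,\qquad k=\eps^{-1/2},\qquad L=j,
\]
and we measure lengths in units of $\lambda_j$ and times in units of $\lambda_j^{2+\delta}$. In these units the viscosity is $\eps\nu$, and the profile is evaluated at the \emph{slow variables} $(r,\eps z,\eps t)$. The radial velocity is $O(\eps)$ and the stress is $\eps T$.

A function is \emph{flat} if all its derivatives are $O(\lambda^\infty)$. Flat terms in the residual are discarded. For example, $T$ is flat on $\{d\les L^{-2}\}$.

\emph{Step 1. The background.} Let $\chi(d)$ equal $1$ for $d\le d_0/2$ and $0$ for $d\ge d_0$. Define $(v^0,p^0)$ by replacing $(J,\psi,p)$ with
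\[
(J,\psi,p)+\chi\big((J,\psi,p)^\ex-(J,\psi,p)^\lam\big).
\]
This is a relative change of order $\eps^2$. Let $R=\NS(v^0,p^0)+\div[\eps T]$. It vanishes for large $X$. Its terms of order $1$ and $\eps$ cancel, by the definitions of $p$ and $T$. For $d\le d_0/2$, it would vanish identically if the profile were the laminar flow. So Proposition~\ref{pro:profile}(i) gives $R=O(\eps^2d^{-C}\omega)$, together with all slow derivatives.

Write the tangential equations in conservation form and integrate in $r$. The values of $J$ and $\psi$ for large $X$ are unchanged, so
\[
\int r^2R_\theta\,dr=\p_zm_1,\qquad\int rR_z\,dr=\p_zm_2,
\]
where $m_1,m_2=O(\eps^2)$ are the changes of $F$ and $N$. Choose $E^0_{\theta z}$ and $E^0_{zz}$, supported in a fixed annulus $\{X_1<X<2X_1\}$ with $X_1$ large, such that $\int r^2E^0_{\theta z}\,dr=m_1$ and $\int rE^0_{zz}\,dr=m_2$. Solve the tangential components of $\div E^0=R$ for $E^0_{r\theta},E^0_{rz}$ by integration from the axis. Solve the radial component for $E^0_{\theta\theta}$, with $E^0_{rr}=0$. Then $E^0$ vanishes for large $X$, and
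\begin{equation}\label{eq:background}
\NS(v^0,p^0)=\div\big(E^0-[\eps T]\big),\qquad E^0=O(\eps^2d^{-C}\omega).
\end{equation}

\emph{Step 2. Symbols.} Let $\sigma=1/100$, $\mathsf v_1=(1,\sqrt2)$, and $\mathsf v_2=(1,-\sqrt2)$. Our fields depend on an extra variable $Y\in\bT^2=\R^2/\mathbb Z^2$, which is eventually evaluated at
\[
Y=t\,\mathsf v_1+r^{2+\delta-\sigma\delta}\,\mathsf v_2\qquad\text{(in the original units).}
\]
Accordingly, $\p_t$ and $\p_r$ denote total derivatives. Let $D_t$ and $D_r$ be their parts which act on $Y$. A bar denotes the average in $Y$, and a field is \emph{slow} if it does not depend on $Y$.

Fix an increasing sequence of powers of two $N_j\sim\lambda_j^{-2-\delta}L^{-5}$. Let $\cM^a$ be the class of smooth axisymmetric fields which vanish for $d\le0$, are periodic functions of $Y'=N_{j-1}Y$ in band $j$, and satisfy there
\begin{equation}\label{eq:class}
|\p^\alpha g|\les_\alpha L^{C_\alpha}\eps^a\,\omega .
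\end{equation}
Here $\p^\alpha$ acts on the slow variables and on $Y'$. The operator $\p_t$ preserves the order $a$, and $\p_r$ lowers it by $\sigma$. The operators $\p_z$ and $\p_t-D_t$ raise it by $1$. Since $\sqrt2$ is Diophantine, $D_t$ and $D_r$ are invertible on fields with zero average. The inverse $D_t^{-1}$ preserves the order, and $D_r^{-1}$ raises it by $\sigma$.

Take a partition $\sum_\beta\chi_\beta^2=1$ of $\{d\ge0\}$ near the origin. Each $\chi_\beta$ is supported in one band, within a cube of side $\sim L^{-10}$ in the slow variables. Its derivatives are polynomial in $L$, and its support meets boundedly many others. We keep only those $\beta$ whose support meets $\{d\ge L^{-2}\}$. On each of these supports, $\omega$ is comparable to a constant.

A \emph{label} is a pair $(\beta,\pm)$. Give the labels finitely many colors, so that different labels with intersecting supports have different colors. For each color $c$ choose $Y_c\in\bT^2$, such that $2^mY_c\ne Y_{c'}$ whenever $c\ne c'$ and $1\le2^m\le\sup_jN_{j+1}/N_j$. The \emph{cell} of a label of color $c$ in band $j$ is
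\[
\supp\chi_\beta\times\big\{Y:\ N_jY=Y_c+s_1\mathsf v_1+s_2\mathsf v_2,\ |s_1|,|s_2|\le s_0\big\}.
\]
For a small fixed $s_0$, different cells are disjoint. On a cell, the \emph{age} $s=s_1/(N_j\lambda_j^{2+\delta})$ ranges over $[-\tau,\tau]$, with $\tau\sim L^5$. In local units, $\p_ts=1$ and $\nabla s=0$.

\emph{Step 3. Pulses.} Fix a label, and freeze $r,\Omega,S,\kappa$ at a point of $\supp\chi_\beta$. Let $\mathsf e=S/|S|$. By Proposition~\ref{pro:profile}(ii) and compactness, there is a fixed $\phi_0\in(0,\pi/2)$ such that $T/\omega$ is a combination of the two vectors
\begin{equation}\label{eq:h}
\mathsf h_\pm=-\sqrt{(\kappa-2)/2}\;\mathsf e\mp\sin\phi_0\;\mathsf e^\perp
\end{equation}
with positive coefficients $\sim1$. Put $c_1=2|S|/\kappa$ and $c_2=|S|-c_1>0$. Define $\varrho$ by $\nu\varrho^2=\sqrt{c_1c_2}\cos\phi_0$. Choose constants $m,m'$ such that $km$ is a non-zero integer and, at the frozen point,
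\[
(m/r,\,m')=\varrho\,\big(\cos\phi_0\,\mathsf e^\perp\mp L^{-8}\mathsf e\big)+O(1/k).
\]
With the unfrozen $\Omega$ and $W$, define
\[
\Phi=m\theta+m'z\pm\varrho\,r\sin\phi_0-s\,(m\Omega+m'W),\qquad\xi=\nabla\Phi .
\]
Then $(\p_t+v^0\cdot\nabla)\Phi=O(\eps L^C)$, and on the cell
\begin{equation}\label{eq:xi}
\xi=\pm\varrho\,\big(\sin\phi_0+sL^{-8}|S|\big)e_r+\varrho\cos\phi_0\,\mathsf e^\perp+O(L^{-5}).
\end{equation}
For a velocity $\mathbf a\,e^{ink\Phi}$ and a pressure $\varpi e^{ink\Phi}/(ink)$, the linearized equations reduce at leading order to
\begin{equation}\label{eq:ode}
\p_s\mathbf a+2\Omega\,e_z\times\mathbf a+\mathbf a_rS+\nu n^2|\xi|^2\mathbf a+\varpi\xi=\mathbf f,\qquad\mathbf a\cdot\xi=0,
\end{equation}
again with unfrozen coefficients.

Write the direction of the main term in~\eqref{eq:xi} as $\sin\phi\,e_r+\cos\phi\,\mathsf e^\perp$, where $\phi=\phi(s)$ and $\phi(0)=\pm\phi_0$. Take a smooth orthonormal frame of $\xi^\perp$ which is within $O(L^{-5})$ of $(\cos\phi\,e_r-\sin\phi\,\mathsf e^\perp,\ \mathsf e)$. In this frame, the homogeneous equation~\eqref{eq:ode} has the matrix
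\[
\cos\phi\begin{pmatrix}0&-c_1\\-c_2&0\end{pmatrix}-\nu n^2|\xi|^2+O(L^{-5}).
\]
The displayed matrix has constant eigenvectors $(1,-\sqrt{c_2/c_1})$ and $(1,\sqrt{c_2/c_1})$, where $c_2/c_1=(\kappa-2)/2$. As $s$ increases, $\cos\phi$ decreases and $|\xi|$ increases. So for $n=1$ the larger eigenvalue is $-2c_3sL^{-8}+O(L^{-5})$, with $c_3\sim1$. Let
\[
\mathcal P(s)=\exp(-c_3s^2L^{-8}).
\]
This envelope is flat for $|s|\ge\tau/2$. Since $\tau L^{-5}\les1$, the propagator from $s'$ to $s\ge s'$ has norm $\les\mathcal P(s)/\mathcal P(s')$ for every $n\ne0$. This has two consequences.

First, suppose that $\mathbf f$ and its derivatives are bounded by powers of $L$ times $\mathcal P$. Then the same is true of the solution $(\mathbf a,\varpi)$ with $\mathbf a(-\tau)=0$. This follows from Duhamel's formula and differentiation of~\eqref{eq:ode}.

Second, let $\mathbf a_\pm$ be the real solution with $n=1$ and $\mathbf f=0$ which starts at $s=-\tau$ from $\mathcal P(-\tau)$ times the first eigenvector. It obeys the same bounds. In the eigenbasis, the coordinates $x=(x_1,x_2)$ of $\mathbf a_\pm/\mathcal P$ satisfy
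\[
\p_sx_1=O(L^{-5})|x|,\qquad\p_sx_2=-2\sqrt{c_1c_2}\cos\phi\;x_2+O(L^{-5})|x| .
\]
Hence $x_2=O(L^{-5})$ and $x_1\sim1$. It follows that
\begin{equation}\label{eq:pulsestress}
(\mathbf a_\pm)_r\,(\mathbf a_\pm)_{\rm tan}=x_1^2\mathcal P^2\cos\phi_0\,\big(\mathsf h_\pm+O(L^{-3})\big).
\end{equation}

\emph{Step 4. Waves.} Let $\cW^a$ be the class of real sums, over all labels and over a finite set of $n\ne0$, of terms $\mathbf a\,e^{ink\Phi}$. We require that $\mathbf a$ is independent of $\theta$, is supported in the cell, and satisfies~\eqref{eq:class} with $\omega$ replaced by $\sqrt\omega\,\mathcal P$. When $\mathbf a\cdot\xi=0$, we always make the term divergence free by replacing it with
\[
\curl\Big(\frac{i\,\xi\times\mathbf a}{nk|\xi|^2}\,e^{ink\Phi}\Big).
\]
This changes it by an element of $\cW^{a+1/2-\sigma}$.

All our approximations will have the form
\begin{equation}\label{eq:form}
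u=v+w,\qquad v-v^0\in\cM^{1-\sigma},\qquad w\in\cW^{1/2}.
\end{equation}
Let $w_1\in\cW^a$ and $w_2\in\cW^{a'}$ be divergence-free waves as above. Terms with different labels do not interact. The angular mean $\langle w_1\otimes w_2\rangle$ belongs to $\cM^{a+a'}$, and
\begin{equation}\label{eq:product}
w_1\cdot\nabla w_2-\langle w_1\cdot\nabla w_2\rangle\in\cW^{a+a'-\sigma},
\end{equation}
because $k\,w_1\cdot\xi\in\cW^{a-\sigma}$.

Suppose that the amplitudes of $w_1$ solve~\eqref{eq:ode} and are then cut off in $\{|s|\ge\tau/2\}$. The cut-off causes a flat error. With the corresponding pressure $p_1$,
\begin{equation}\label{eq:linear}
\cL_vw_1+\nabla p_1-\sum\mathbf f\,e^{ink\Phi}\in\cW^{a+1/2-\sigma}.
\end{equation}
Indeed, the largest omitted terms are of three kinds: $k(v-v^0)\cdot\xi$ times the amplitude, the curl correction, and the viscous and pressure terms in which one radial derivative falls on the amplitude. Each gains $\eps^{1/2-\sigma}$.

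Now let $\mathbf w_{\beta\pm}=\chi(s_1/s_0)\chi(s_2/s_0)\,\mathbf a_\pm\cos k\Phi$, where $\chi\in C_0^\infty(-1,1)$ equals $1$ on $[-1/2,1/2]$. Let $\mathsf H_{\beta\pm}$ be the average in $\theta$ and $Y$ of the product of its radial and tangential parts. By~\eqref{eq:pulsestress}, $\mathsf H_{\beta\pm}$ has length $\sim L^{-1}$ and direction $\mathsf h_\pm+O(L^{-3})$. So on $\supp\chi_\beta$,
\[
T=c_{\beta+}^2\mathsf H_{\beta+}+c_{\beta-}^2\mathsf H_{\beta-},\qquad c_{\beta\pm}^2\sim L\omega .
\]
The \emph{primary wave} $w^0\in\cW^{1/2}$ is the divergence-free version of $\sum\sqrt\eps\,\chi_\beta c_{\beta\pm}\mathbf w_{\beta\pm}$. The active part of $\overline{\langle w^0\otimes w^0\rangle}$ is $\eps T$, up to flat terms and $\cM^{3/2-\sigma}$.

\emph{Step 5. Corrections.} Up to flat terms, we write the residual as
\[
\NS(u,p)=\div E+R+G .
\]
Here $E$ is a slow symmetric tensor, $R$ is axisymmetric with $\overline R=0$, and $G$ is a wave. The divergence of a tensor $C\in\cM^a$ contributes $\overline C\in\cM^a$ to $E$ and $\div(C-\overline C)\in\cM^{a-\sigma}$ to $R$. We use four operations.

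\emph{5a. Removing $G\in\cW^a$, $a>1/2$.} Solve~\eqref{eq:ode} with source $-G$. By~\eqref{eq:product} and~\eqref{eq:linear}, the new errors are a wave in $\cW^{a+2/5}$ and the divergence of a tensor in $\cM^{a+1/2}$.

\emph{5b. Removing the active part of $E\in\cM^a$, $a\ge1+\sigma$.} On $\supp\chi_\beta$, write this part as $-\eps(g_{\beta+}\mathsf H_{\beta+}+g_{\beta-}\mathsf H_{\beta-})$. Add the wave
\[
\sum\sqrt\eps\,\chi_\beta\,\frac{g_{\beta\pm}}{2c_{\beta\pm}}\,\mathbf w_{\beta\pm}\in\cW^{a-1/2}.
\]
Its cross term with $w^0$ cancels the active part, and the new active error is in $\cM^{a+\sigma}$. The other new errors are passive terms in $\cM^a$, a term of $R$ in $\cM^{a-\sigma}$, and a wave in $\cW^{a-1/10}$.

The remaining two operations add a mean flow $v'=\mathcal CK\in\cM^a$, with $a\ge1-\sigma$, and a pressure $p'$. The interaction of $v'$ with $w$ lies in $\cW^a$. The viscous term, and the interactions with $v-v^0$ and with $v'$, are divergences of tensors in $\cM^{a+1-\sigma}$. So we only need to consider
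\begin{equation}\label{eq:meanlin}
\p_tv'+\div(v^0\otimes v'+v'\otimes v^0)+\nabla p' .
\end{equation}

\emph{5c. Removing $R\in\cM^a$.} Take
\[
K=-D_t^{-1}D_r^{-1}R_{\rm tan}\in\cM^{a+\sigma},\qquad p'=-D_r^{-1}(R_r-2\Omega v'_\theta).
\]
The middle term of~\eqref{eq:meanlin} is $-2\Omega v'_\theta e_r$ modulo $\cM^{a+1-\sigma}$. So~\eqref{eq:meanlin} has zero average and equals $-R$ modulo $\cM^{a+\sigma}$.

\emph{5d. Removing a passive $E\in\cM^a$.} By a partition of unity, assume that $E$ is supported in one band. Choose slow $v'_\theta,v'_z$, supported in $C\le r\le2C$ in local units, where $C$ is so large that $v^0$ is the exterior flow there. With $H=E+v^0\otimes v'+v'\otimes v^0$, we require
\begin{gather*}
\int r^2v'_\theta\,dr=\int rv'_z\,dr=\int r^2H_{\theta z}\,dr=0,\\
\int\frac{H_{\theta\theta}-H_{rr}}r\,dr=\int r\Big(H_{zz}-\frac{H_{rr}+H_{\theta\theta}}2\Big)dr=0 .
\end{gather*}
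In $H$ we omit the terms containing $v^0_r$ or $v'_r$, which lie in $\cM^{a+1}$. This is the linear system of Lemma~\ref{lem:repair}, so it has a solution in $\cM^a$.

The first two conditions give $v'=\mathcal CK$ with $K$ slow and compactly supported. So $\p_tv'$ is the divergence of a tensor in $\cM^{a+1}$. Put
\[
p'=-H_{rr}+\int_0^r(H_{\theta\theta}-H_{rr})\,\frac{dr'}{r'} .
\]
It has compact support, it cancels the radial component of $\div H$, and $\int r(H_{zz}+p')\,dr=0$. By~\eqref{eq:div}, only $\p_zH_{\theta z}$ and $\p_z(H_{zz}+p')$ remain. Integrating from the axis, as in Step 1, we write them as the divergence of a compactly supported tensor in $\cM^{a+1}$. Radial integration preserves~\eqref{eq:class}, because $\omega$ is non-decreasing in $r$.

\emph{Step 6. Iteration.} Say that an approximation has \emph{accuracy} $a$ if $E,R\in\cM^a$ and $G\in\cW^{a-1/4}$.

Consider $v^0+w^0$, and cut off $E^0$ to $\{d\ges L^{-2}\}$. By~\eqref{eq:background} and Step 4, the active error is in $\cM^{3/2-\sigma}$ and the passive error is in $\cM^1$. Moreover, $R\in\cM^{1-\sigma}$ and $G\in\cW^{9/10}$. Applying \emph{5c} twice and then \emph{5d} gives accuracy $1+\sigma$. If the accuracy is $a\ge1+\sigma$, the sequence \emph{5a, 5b, 5c, 5c, 5d} gives accuracy $a+\sigma$. The form~\eqref{eq:form} is preserved, and $w-w^0\in\cW^{1/2+\sigma}$.

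Evaluate $Y$ and return to the original units. Each derivative costs a fixed power of $\lambda$. So the derivatives of order $l$ of the $n$-th correction, and of the $n$-th residual, are $O(\lambda^{\delta\sigma n-C(1+l)})$ with $C$ independent of $n$. Multiply the potentials and the pressure of the $n$-th correction by $\chi(\lambda/\ell_n)$, and let $\ell_n\to0$ sufficiently fast, as in Borel's lemma. The sum is locally finite away from the origin. For each $l$ and all large $n$, it differs from the $n$-th approximation by a bound of the same form. Hence its residual is flat.

Finally, cut off the swirl, the stream function, the potentials, and the pressure at a small fixed value of $\lambda$. This gives $(u,p)$ with $f=\NS(u,p)\in C_0^\infty$. In local units, $u$ and $p$ are bounded and $\nabla u=O(L^C)$, which proves~\eqref{eq:ubounds}. The swirl in the core gives the lower bound for $\norm{u(t)}_{L^\infty}$.

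\emph{Step 7. Amplification.} Let $\p_\theta$ act on cylindrical components. By rotation invariance,
\begin{equation}\label{eq:rot}
\cL_u\,\p_\theta u+\nabla\p_\theta p=\p_\theta f .
\end{equation}
After evaluation of $Y$, the cells split into a locally finite family of disjoint, compact, rotation-invariant sets, each of duration $\les L^5\lambda^{2+\delta}$. The fields $\p_\theta u$ and $\p_\theta p$ are supported in their union. So their restrictions to any one of these sets are smooth and solve~\eqref{eq:rot} with the restricted right-hand side.

For small $\mu$, choose such a set inside $\{2\mu<t<3\mu\}$, with $\lambda\sim\sqrt\mu$, $\omega\sim1$, and $\chi_\beta\ges1$. At age zero, the $L^2$ norm of $w$ on this set is at least $\mu^C$. By Poincar\'e's inequality in $\theta$, so is that of $\p_\theta u$. Since $f$ is flat, the normalized restriction of $\p_\theta u$ satisfies~\eqref{eq:amplifying}.
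\end{proof}

\section{Proof of the branching criterion}\label{sec:branch}

Let $u$ and $K$ be as in Theorem~\ref{thm:branch}. Fix a closed ball $K'\subset\cO$ disjoint from $K$. We write $\norm\cdot$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\cO)$, and $D\phi=\nabla\phi+\nabla\phi^T$.

We construct $b$ and a solution $w$ of $\bP\cL_{u+b}w=0$ together, forward in time from a small positive time. Set
\[
m(t)=\sup_{s\le t}e^{-s}\norm{w(s)}.
\]
Throughout, $\norm b_{C^{N_0}}\le1/2$ for a large fixed $N_0$. The standard $L^2$ regularity estimates for the Stokes system~\cite{Sohr} have constants which are polynomial in the norms of the coefficients. So for small $t$,
\begin{equation}\label{eq:reg}
\norm{w(t)}_{H^5}+\norm{\p_tw(t)}_{H^3}\le t^{-C_1}m(t),
\end{equation}
provided that $w$ is defined on $[t-t^5,t]$. This will always be the case.

For divergence-free $b\in C_0^\infty(\cO)$ and $\phi\in L^2_\sigma\cap H^1$,
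\begin{equation}\label{eq:dual}
-\langle b\cdot\nabla w+w\cdot\nabla b,\phi\rangle=\langle w,\bP(D\phi\,b)\rangle .
\end{equation}

\begin{lemma}[Transfer]\label{lem:transfer}
For every $n\ge N_0$ there is $n'\ge n$, and for every small $\mu$ there is $\tau\le\mu^n$, with the following property. Let $\{K_1,K_2\}=\{K,K'\}$, $t\in[\mu,4\mu]$, and $\phi\in L^2_\sigma\cap H^5$. Suppose that $b$ vanishes after time $t$, and that
\[
m(t)\le\mu^{-n},\qquad\norm\phi_{H^5}\le\mu^{-n},\qquad\sup_{K_1}|w(t)|\ge\mu^n,\qquad\sup_{K_2}|D\phi|\ge\mu^n .
\]
Then we can add to $b$ a divergence-free field, supported in $(t,t+\tau)$ and close to $K\cup K'$, with $C^n$ norm at most $\mu^n$, so that
\[
|\langle w(t+\tau),\phi\rangle|\ge\mu^{n'}.
\]
Its $C^l$ norm is bounded in terms of $l,n,\mu$ for every $l$.
\end{lemma}

We call a time $t$ \emph{good} if the field $b$ constructed so far vanishes after $t$, and $\sup_K|w(t)|\ge t^2m(t)>0$.

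\begin{lemma}[Gain over one scale]\label{lem:gain}
For every $N\ge N_0$ there is $\mu_N>0$ with the following property. If $\mu\le\mu_N$ is good, then $b$ can be continued, with $C^N$ norm at most $\mu^N$ after time $\mu$, up to a good time $\mu'\in(\mu,4\mu]$ at which $m(\mu')\ge\mu^{-N}m(\mu)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
We call a quantity \emph{moderate} if it is at most $\mu^{-C}$ and \emph{visible} if it is at least $\mu^C$, where $C$ depends only on $n$, $u$, and the geometry. We first find divergence-free $b_1,b_2,b_3\in C_0^\infty(\cO)$, with moderate norms, such that
\begin{equation}\label{eq:chain}
|\langle w(t),\phi_3\rangle|\ \text{is visible},\qquad\text{where }\phi_0=\phi,\quad\phi_j=\bP(D\phi_{j-1}\,b_j).
\end{equation}
Since $\bP$ is bounded on Sobolev spaces, each $\norm{\phi_j}_{H^{5-j}}$ is then moderate. Let $x_1\in K_1$ and $x_2\in K_2$ be points where the two suprema are attained.

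\emph{1. Crossing by the pressure.} Let $\mathsf G(x,x')$ be the Neumann function of $\cO$, or the Green function if there is no boundary. Take $b_1=\mathsf e\times\nabla\chi_\rho$, where $\mathsf e$ is a unit vector and $\chi_\rho$ is a mollifier of radius $\rho$ centered at $x_2$. Near $K_1$, we have $\phi_1=\nabla H_\rho$. Integrating by parts, we find that, up to sign and a moderate multiple of $\rho$ in $C^3$, $H_\rho$ equals
\[
H(x')=\mathsf e\cdot\curl_x\big(D\phi\,\nabla_x\mathsf G\big)(x_2,x')=\mathsf d\cdot\nabla_x\mathsf G(x_2,x')+\mathsf M:\nabla_x^2\mathsf G(x_2,x').
\]
Here $\mathsf d$ is a vector, and $2\mathsf M$ is, up to sign, the commutator of $D\phi(x_2)$ with the matrix $\mathsf e\,\times$. A trace-free symmetric matrix which commutes with all skew matrices is zero. So we can choose $\mathsf e$ with $|\mathsf M|\ges\mu^n$.

The matrix $\mathsf M$ is symmetric and trace free. Whenever $(\mathsf d,\mathsf M)\ne0$, the function $H$ is harmonic in $\cO\setminus\{x_2\}$ and unbounded near $x_2$. Hence $\nabla^2H$ does not vanish to infinite order at $x_1$. By compactness, its order of vanishing is bounded by some $l$, uniformly in $x_1$, $x_2$, and $(\mathsf d,\mathsf M)$. Taylor's formula gives
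\[
\sup_{|x'-x_1|\le\rho'}|\nabla^2H|\ges(\rho')^l\,\big(|\mathsf d|+|\mathsf M|\big)
\]
for small $\rho'$. We choose first $\rho'$ and then $\rho$ as high powers of $\mu$. By~\eqref{eq:reg}, we obtain a point $x_3$ near $x_1$ at which $w_0=w(x_3,t)$ and $D_0=D\phi_1(x_3)$ both have visible norm.

\emph{2. Local coupling.} For $j=2,3$, take $b_j=\mathbf b_j((x-x_3)/\rho'')$, with $\mathbf b_j$ divergence free and supported in the unit ball. The projector $\bP$ fixes $w_0\cdot\nabla b_3$. So~\eqref{eq:dual} gives
\[
\langle w(t),\phi_3\rangle=-(\rho'')^2\int(w_0\cdot\nabla\mathbf b_3)\cdot D_0\mathbf b_2\,dx
\]
up to a moderate multiple of $(\rho'')^3$.

Suppose that the integral vanishes for all $\mathbf b_2,\mathbf b_3$. Testing with rapidly oscillating fields gives $(w_0\cdot\xi)\,\mathbf a\cdot D_0\mathbf a=0$ whenever $\mathbf a\cdot\xi=0$. This forces $w_0=0$ or $D_0=0$. By compactness, a fixed finite family of pairs contains one for which the integral has size $\ges|w_0||D_0|$. Taking $\rho''$ to be a high power of $\mu$ proves~\eqref{eq:chain}.

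\emph{3. Three kicks.} Suppose that $|\langle w(t'),\phi_j\rangle|$ is visible. We compare the unperturbed continuation with the one obtained by adding $\eta\,\chi((s-t')/\tau_j)\,b_j$ to $b$, where $\chi\in C_0^\infty(0,1)$ has integral one. Let $\widetilde w$ be their difference. For small $\tau_j$, the energy estimate bounds $\norm{\widetilde w}$ by a moderate multiple of $\eta\tau_j$.

Let $\mathsf A$ be the Stokes operator. Since $L^2_\sigma\cap H^1$ is contained in the domain of $\mathsf A^{1/8}$,
\[
\norm{(e^{-s\mathsf A}-1)\phi_{j-1}}\les s^{1/8}\norm{\phi_{j-1}}_{H^1}.
\]
Also $\norm{e^{-s\mathsf A}\bP\div}_{L^2\to L^2}\les s^{-1/2}$. Duhamel's formula, \eqref{eq:reg}, and~\eqref{eq:dual} now give
\[
\langle\widetilde w(t'+\tau_j),\phi_{j-1}\rangle=\eta\tau_j\big(\langle w(t'),\phi_j\rangle+O(\mu^{-C}\tau_j^{1/8})\big).
\]
Choose $\tau_j$ to be a power of $\mu$ so high that the error is negligible. Then choose $\eta$ to be a power of $\mu$ so high that the kick has $C^n$ norm at most $\mu^n$. For one of the two continuations, $|\langle w(t'+\tau_j),\phi_{j-1}\rangle|$ is visible. We do this for $j=3,2,1$ and let $\tau=\tau_1+\tau_2+\tau_3$.
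\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
Normalize $m(\mu)=1$.

\emph{1. An amplified direction.} Let $\phi_\mu$ be as in~\eqref{eq:amplifying}, with $\norm{\phi_\mu(t_2)}=1$. Solve the adjoint equation
\[
-\p_t\phi+\mathsf A\phi-\bP(D\phi\,u)=0,\qquad\phi(t_2)=\phi_\mu(t_2),
\]
backward to time $2\mu$. Then $1=\int_{2\mu}^{t_2}\langle\bP\cL_u\phi_\mu,\phi\rangle\,dt$. Let $t_1$ maximize $e^t\norm{\phi(t)}$ on $[2\mu,t_2]$, and rescale $\phi$ so that $\norm{\phi(t_1)}=1$. By~\eqref{eq:amplifying},
\begin{equation}\label{eq:small}
\norm{\phi(t_2)}=O(\mu^\infty).
\end{equation}
Gr\"onwall's inequality gives $t_2-t_1\ge t_1^5$, so $\norm{\phi(t_1)}_{H^5}\le\mu^{-C}$ as in~\eqref{eq:reg}. At the maximum, the energy identity gives $\int u\cdot D\phi\,\phi\,dx\ge1$. Therefore $\sup_K|D\phi(t_1)|\ges\mu^2$.

\emph{2. Growth.} We describe a continuation of $b$ and show that $m$ reaches $\mu^{-N}$ by time $t_2$. Suppose that it does not.

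Fix a divergence-free $\varphi\in C_0^\infty(K')$, $\varphi\neq0$. Apply Lemma~\ref{lem:transfer} at time $\mu$, with $n=N$, $K_1=K$, and target $\varphi$. At a time $t_0\le\mu+\mu^N$, we obtain $|\langle w(t_0),\varphi\rangle|\ge\mu^{n_1}$, where $n_1=n_1(N)$.

After that we keep $b=0$. Since $u=0$ on $K'$, the field
\[
\varphi_l(t)=\sum_{i\le l}\frac{(t_0-t)^i}{i!}\,\Delta^i\varphi
\]
satisfies $\frac d{dt}\langle w,\varphi_l\rangle=O(\mu^{l-N})$. Taking $l$ large, we see that $\sup_{K'}|w(t)|\ge\mu^{n_1+1}$ for as long as we wait.

Apply Lemma~\ref{lem:transfer} again, with $n=n_1+1$, $K_1=K'$, and target $\phi(t_1)$, on an interval which ends at $t_1$. Keep $b=0$ afterwards. Then
\[
|\langle w(t_2),\phi(t_2)\rangle|=|\langle w(t_1),\phi(t_1)\rangle|\ge\mu^{n_2},\qquad n_2=n_2(N).
\]
For small $\mu$, this and~\eqref{eq:small} contradict $m(t_2)\le\mu^{-N}$.

\emph{3. The next good time.} Let $t'$ be the first time at which $m=\mu^{-N}$. There the derivative of $e^{-t}\norm w$ is non-negative. The energy identity gives
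\[
\norm w^2\le\int|\nabla(u+b)||w|^2\,dx,\qquad\text{and so}\qquad\norm{w(t')}_{L^2(K)}\ge\tfrac12t'\,m(t').
\]
If $t'$ lies in one of the two transfer intervals, let $\mu'$ be the end of that interval. Otherwise let $\mu'=t'$. We stop the procedure at $\mu'$. Since $\mu'-t'\le\mu^{N_0}$, \eqref{eq:reg} shows that $\mu'$ is good when $N_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
We may assume that $\mu_N$ decreases to zero. Fix a divergence-free $\varphi_0\in C_0^\infty(K)$, $\varphi_0\ne0$. For small $\mu$, start $w$ from $\varphi_0$ at time $\mu-\mu^5$, with $b=0$. Up to time $\mu$, both $\langle w,\varphi_0\rangle$ and $m$ change by $o(1)$. So $\mu$ is good.

Apply Lemma~\ref{lem:gain} repeatedly, each time with the largest $N$ allowed at the current good time. The function $m$ grows at a bounded rate on $[\mu,1]$. So after finitely many steps we reach a good time $t_*\in(\mu_{N_0},4\mu_{N_0}]$. Put $b=0$ after $t_*$, and normalize $m(t_*)=1$. Then
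\begin{equation}\label{eq:nontrivial}
\sup_K|w(t_*)|\ge\mu_{N_0}^2 .
\end{equation}
Every interval $[t,4t]\subset[\mu,\mu_N]$ contains one of the good times. Hence, for each $N\ge N_0$,
\begin{equation}\label{eq:flat}
m(t)\le(4t)^N,\qquad\max_{|\alpha|\le N}|\p_{x,t}^\alpha b(x,t)|\le t^N\qquad\text{for }\mu\le t\le\mu_N/4 .
\end{equation}

On compact time intervals in $(0,\infty)$, all derivatives of $b$, and hence of $w$, are bounded independently of $\mu$. Let $\mu\to0$ along a subsequence. The limit $(b,w)$ solves $\bP\cL_{u+b}w=0$ for $t>0$, and $w\not\equiv0$ by~\eqref{eq:nontrivial}. By~\eqref{eq:flat}, $b$ extends smoothly by zero to $t\le0$, and $\norm{w(t)}=O(t^\infty)$. The higher-order versions of~\eqref{eq:reg} give the same decay for all Sobolev norms of all time derivatives of $w$. So $w$ also extends smoothly by zero.
\end{proof}

\appendix
\section{The laminar core}\label{app:core}

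\begin{proof}[Proof of Lemma~\ref{lem:core}]
\emph{1. The equations.} Write the radial velocity as $rG$, so that $G=-\frac1{2y}\int_0^yW_z\,dy'$. After a dilation by $\ell$, and with $\eps=\ell^\delta$, the axisymmetric Navier-Stokes equations are
\begin{equation}\label{eq:axi}
\begin{aligned}
D\Omega+2G\Omega&=\nu\,(2y\Omega_{yy}+4\Omega_y+\eps^2\Omega_{zz}),\\
DW+p_z&=\nu\,(2yW_{yy}+2W_y+\eps^2W_{zz}),\\
p_y&=\Omega^2-\eps^2\,(DG+G^2+\nu W_{yz}-\nu\eps^2G_{zz}),
\end{aligned}
\end{equation}
where $D=\p_t+W\p_z+2Gy\p_y$. We prescribe on the axis
\[
\Omega=\Omega_0:=\nu^{-1/4}e^{-\Lambda\vt}q^{-1-\delta/2},\qquad W=W_0,\qquad p=P .
\]
These data determine the Taylor series in $y$. So it suffices to solve~\eqref{eq:axi} analytically near each point of the circle $\{q=1\}$, with smooth dependence on $\eps^2$. The local solutions then agree on overlaps and under dilations. For $\eps=0$, the system says that $T=0$ and $p_y=\Omega^2$.

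Locally we put $\xi=\Lambda y/\nu$, $\Omega=\Omega_0f_1$, and $W=W_0+\Lambda^{-1}f_2$. Let $\mathsf L_j=2\xi\p_\xi^2+2j\p_\xi$. After eliminating $p$, the equations become
\begin{equation}\label{eq:fixed}
\begin{aligned}
\mathsf L_2f_1&=-\mu f_1+\Lambda^{-1}\cN_1+\eps^2\cN_2,\\
\mathsf L_1f_2&=\alpha+\Lambda^{-1}\cN_3+\nu^{1/2}\cN_4+\eps^2\cN_5 .
\end{aligned}
\end{equation}
Here $\alpha$ is defined in~\eqref{eq:alpha}, and by~\eqref{eq:qder},
\[
\mu=\vt_t+W_0\vt_z=\frac{\zeta^2\,(1-\delta-2\vt+2\vt^2)}{qH}\sim\zeta^2 .
\]
The terms of order $1/\Lambda$ are
\[
\cN_1=Df_1+\Big(2G-f_2\vt_z-\big(1+\tfrac\delta2\big)\frac{Dq}q\Big)f_1,\qquad\cN_3=Df_2+f_2\,\p_zW_0 .
\]
The term $\nu^{1/2}\cN_4$ is $\p_z\int_0^y\Omega^2\,dy'$, and $\cN_2,\cN_5$ collect the terms with a factor $\eps^2$.

\emph{2. Existence.} Let $\eta$ be the displacement of $(z,t)$ from a point of the circle. For $f=\sum f_{n\beta}\,\xi^n\eta^\beta$, put $N=2n+|\beta|$ and
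\[
\norm f_{\cA_l}=\sum(N+1)^l\binom N{|\beta|}^{-1}R^n\rho^{|\beta|}|f_{n\beta}| .
\]
These series converge for $\sqrt{|\xi|/R}+|\eta|/\rho<1$. For $l\ge0$, $\cA_l$ is a Banach algebra, by Vandermonde's identity. We take $\rho$ so small that all coefficients in~\eqref{eq:fixed} belong to $\cA_2$.

Each of $\p_z$, $\p_t$, $\xi\p_\xi$ maps $\cA_l$ to $\cA_{l-1}$. The average $\xi^{-1}\int_0^\xi$ is bounded on $\cA_l$. Multiplication by $\xi$ changes the weight of a monomial in $\cA_0$ by the factor
\[
R\,\frac{(2n+1)(2n+2)}{(N+1)(N+2)}.
\]
Hence $\int_0^\xi$ maps $\cA_l$ to $\cA_{l+1}$. Similarly, $\int_0^\xi$ composed with the average maps $\cA_l$ to $\cA_{l+2}$, and so does
\[
\mathsf L_j^{-1}\colon\xi^n\mapsto\frac{\xi^{n+1}}{2(n+1)(n+j)}.
\]
It follows that each $\cN_i$ is a continuous polynomial map $\cA_2^2\to\cA_0$. The worst term is $\p_z\int_0^\xi G_{zz}$, which loses four orders and gains two. The bounds for $\cN_1,\cN_3$ are uniform in $\Lambda\ge1$. The others are uniform in $\nu,\eps\le1$ for fixed $\Lambda$.

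The operator $\mathsf L_2^{-1}\mu$ raises the order of vanishing in $\xi$, and it has norm $O(n^{-2})$ on the series in $\cA_2$ which are divisible by $\xi^n$. So $1+\mathsf L_2^{-1}\mu$ is invertible for every $R$. The contraction principle gives a solution of~\eqref{eq:fixed}, smooth in $\eps^2$, within $C/\Lambda+C_\Lambda(\nu^{1/2}+\eps^2)$ of
\[
f_1=\mathsf B(\mu\xi),\qquad f_2=\tfrac12\alpha\xi,\qquad\mathsf B(s)=\sum_{n\ge0}\frac{(-s/2)^n}{n!\,(n+1)!}.
\]

\emph{3. The edge.} In terms of the Bessel function of order one, $\mathsf B(s)=2\mathsf J_1(\sqrt{2s})/\sqrt{2s}$. Choose $s_*$ slightly below its first positive zero, so that $-s_*\mathsf B'(s_*)/\mathsf B(s_*)>1$. By~\eqref{eq:alpha}, $\mu>0$ on $\{\alpha=0\}$. So there is a smooth $\xi_e>0$ on the circle such that $\mu\xi_e\le s_*$, with equality in a neighborhood $V$ of $\{\alpha=0\}$. Take $R=8\max\xi_e$ and $\eps=0$. For large $\Lambda$ and small $\nu$, we have $f_1\ges1$ on $[0,\xi_e]$.

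At the two points where $\zeta=0$, the limiting value of $\cN_1$ is
\[
-\p_zW_0-\big(1+\tfrac\delta2\big)q_t=-1-\tfrac\delta2\vt<0 .
\]
Hence $\mathsf L_2f_1<0$ in a fixed neighborhood of these points. Elsewhere $\mu\ges1$, and the same inequality holds. Since $\xi\,\mathsf L_2f_1=2\p_\xi(\xi^2\p_\xi f_1)$, we get $S_\theta<0$ on $(0,\xi_e]$.

Finally, consider $\xi=\xi_e$. On $V$ we have $\kappa\ge a=-2\xi\,\p_\xi f_1/f_1>2$. Off $V$ we have $|\p_\xi f_2|\ges1$, so $|S_z|/\Omega\ges_\Lambda\nu^{-1/4}$, while $a$ is bounded. Thus $\kappa>2$ there as well when $\nu$ is small.
\end{proof}

\end{document}
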